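# Logarithmic Sobolev inequalities and rapid mixing for the SYK model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the standard quantum Gibbs samplers for the Sachdev–Ye–Kitaev (SYK) model satisfy the logarithmic Sobolev inequality and its modified form with size-independent constants, above a constant temperature. They therefore mix in time $O(\log n)$, whereas the known spectral gap yields $O(n)$. The same conclusions hold for all-to-all $k$-local Hamiltonians at high temperature and for weakly interacting fermions at any temperature. The main tool is a Bakry–Émery criterion for fermions that uses no spatial locality and is sharp at infinite temperature.

## 1. Introduction

### 1.1 Setting

Let $n$ be even. Let $\psi_1,\dots,\psi_n$ be Hermitian matrices of size $2^{n/2}$ with $\{\psi_a,\psi_b\}=2\delta_{ab}$. For a nonempty set $I$ of even size, put $\psi_I=i^{|I|/2}\prod_{a\in I}\psi_a$, with the factors in increasing order.

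An *even Hamiltonian* is $H=\sum_I h_I\psi_I$ with real $h_I$. Its degree is the largest $|I|$ that occurs. Its local strength is $|H|_{\rm loc}=\max_a\sum_{I\ni a}|h_I|$. We absorb the inverse temperature into $H$, so the Gibbs state is $\sigma=e^{-H}/\operatorname{tr}e^{-H}$.

The coupling operators $A_a$ are the $\psi_a$ for fermions and the single-site Pauli matrices for qubits. Write $A_a=\sum_\nu A_a^\nu$ with $[H,A_a^\nu]=\nu A_a^\nu$. We consider generators
$$\mathcal L\rho=-i[B,\rho]+\sum_j\Big(L_j\rho L_j^*-\tfrac12\{L_j^*L_j,\rho\}\Big)$$
of the following kinds, which we call the *standard samplers*.

* **Chen–Kastoryano–Gilyén (CKG) [3].** Here $j=(a,\omega)$, the variable $\omega$ is integrated over $\mathbb R$, and
$$L_{a,\omega}=\gamma(\omega)^{1/2}(2\pi)^{-1/4}\sum_\nu e^{-(\omega-\nu)^2/4}A_a^\nu .$$
The weight is $\gamma(\omega)=e^{-(\omega+1)^2/2}$ or $\gamma(\omega)=e^{-\max(\omega+1/2,\,0)}$, and $B$ is the coherent term of [3].
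* **Davies.** Here $L_{a,\nu}=\min(1,e^{-\nu})^{1/2}A_a^\nu$ and $B=0$.

Each of these fixes $\sigma$ and is KMS-symmetric. That is, the Heisenberg generator $\mathcal L^\dagger$ is self-adjoint for the inner product $\operatorname{tr}(\sigma^{1/2}X^*\sigma^{1/2}Y)$. We use nothing else about $B$. The KMS Dirichlet form is
$$\mathcal Q(\sigma^{1/4}X\sigma^{1/4})=-\operatorname{tr}(\sigma^{1/2}X^*\sigma^{1/2}\mathcal L^\dagger X).$$

Let $D(\rho\|\sigma)=\operatorname{tr}\rho(\log\rho-\log\sigma)$. We say that $\mathcal L$ has *log-Sobolev rate* $c$ if, for all states $\rho$ and all $t\ge0$,
$$c\,D(\rho\|\sigma)\le \mathcal Q(\rho^{1/2}),\qquad D(e^{t\mathcal L}\rho\|\sigma)\le e^{-ct}D(\rho\|\sigma).\tag{1}$$
These are the logarithmic Sobolev inequality (LSI) and the modified logarithmic Sobolev inequality (MLSI).

### 1.2 Previous results

* **SYK.** Cai, Zhan and Zlokapa [2] proved that the SYK model admits a Gibbs sampler with a size-independent spectral gap at high temperature. Since $\log\|\sigma^{-1}\|$ is of order $n$, a gap yields mixing time $O(n)$ and log-Sobolev constants $\Omega(1/n)$.
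* **Lattices.** Chen, Ding and Lu [4] proved size-independent LSI and MLSI for finite-range spin systems, in one dimension at every temperature and in any fixed dimension at high temperature. Gao, Guo and Wang [5] proved a size-independent complete MLSI in one dimension. These proofs rest on spatial locality.
* **All-to-all systems of bounded local strength.** At high temperature, Bergamaschi [6] proved polynomial-time mixing, and rapid mixing for two-body interactions is proved in [7]. The SYK model is outside this class: its local strength is of order $n^{(q-1)/2}$ in degree $q$.
* **Weakly interacting lattice fermions.** A spectral gap [8, 9] and rapid mixing [10] are known.

To our knowledge, rapid mixing of the SYK model was open, as was a size-independent LSI or MLSI for each of the classes below.

### 1.3 New results

**Theorem 1 (SYK).** There is a universal $c>0$, and for each even $q$ there is $\beta_q>0$, with the following property. Let $(J_I)_{|I|=q}$ be independent symmetric random variables with $\mathbb E e^{tJ_I}\le \exp(t^2n^{1-q}/2)$ for all real $t$. Gaussians of variance $n^{1-q}$ are an example. With probability at least $1-e^{-n}$, simultaneously for all $0\le\beta\le\beta_q$, the standard samplers of
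$$H=\beta\sum_{|I|=q}J_I\psi_I$$
have log-Sobolev rate $c$. Moreover, for every state $\rho$,
$$\|e^{t\mathcal L}\rho-\sigma\|_1\le\varepsilon\quad\text{whenever}\quad t\ge c^{-1}\log(6n/\varepsilon^2).$$

The order $\log n$ cannot be improved on this range of $\beta$. At $\beta=0$ the occupation numbers perform a random walk on the hypercube $\{0,1\}^{n/2}$.

**Theorem 2 (arbitrary interaction graphs).**

(a) For every $q$ and $R\ge 0$ there are $g(q,R)>0$ and $c(R)>0$ such that the following holds. Let $H=H_0+H_1$ be even, where $H_0$ is quadratic with $|H_0|_{\rm loc}\le R/2$, and $H_1$ has degree at most $q$ with $|H_1|_{\rm loc}\le g(q,R)$. Then the standard samplers have log-Sobolev rate $c(R)$.

(b) Let $H=\sum_P h_PP$ be a qubit Hamiltonian whose Pauli strings have weight at most $k$. If $\max_i\sum_{P:\,i\in\operatorname{supp}P}|h_P|\le g(2k,0)$, then the standard samplers have log-Sobolev rate $c(0)$.

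Part (a) includes the weakly coupled Fermi–Hubbard model on any bounded-degree graph at any fixed temperature. We make no claim about SYK at low temperature, or about the complete (ancilla-stable) MLSI.

### 1.4 Method and credit

We start from two ideas of Liu, Wan and Wu [1].

First, they prove entropy decay for fermionic semigroups with linear jumps by comparison with a reference generator whose jumps are $\sigma^{1/4}\psi_a\sigma^{-1/4}$. The comparison works because the modular flow preserves the span of the Majorana operators [1, §7]. Second, they test entropy inequalities against the GNS form $\sum_j\|[L_j,X]\sigma^{1/2}\|^2$ on non-self-adjoint $X$ [1, §5].

With interactions, the span is no longer preserved. We show that the associated derivations still close under the modular flow, with operator coefficients that are almost scalar. This is enough for the comparison.

The main new step is Theorem 4, an LSI for the reference form on all matrices. We prove it by applying the inequality, with its unknown optimal constant, to the derivatives of its own extremizer. The resulting second-order term cancels exactly against the second-order term of a Bochner inequality.

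Combining extremizers with the curvature condition of Bakry and Émery [11] goes back to Rothaus [12]. A fermionic Bochner inequality and a comparison with classical dynamics are also the ingredients of the spectral gap proof in [2]. We prove the versions we need.

## 2. Reduction to the GNS form

Let $\mathcal H$ be the space of matrices with inner product $\langle\xi,\eta\rangle=\operatorname{tr}\xi^*\eta$, and put $\Omega=\sigma^{1/2}$. Vectors of $\mathcal H$ and $\mathcal H^n$ carry the Hilbert–Schmidt norm. Hamiltonians, block matrices and linear maps carry the operator norm. Define
$$U_t\xi=e^{itH}\xi e^{-itH},\qquad W\xi=-\tfrac12\big((\log\sigma)\xi+\xi\log\sigma\big),$$
$$\operatorname{Ent}(\xi)=\operatorname{tr}(\xi^*\xi\log\xi^*\xi)-\|\xi\|^2\log\|\xi\|^2+\langle\xi,W\xi\rangle .$$
The functional $\operatorname{Ent}$ is $2$-homogeneous and $U_t$-invariant. For $\|\xi\|=1$,
$$\operatorname{Ent}(\xi)=\tfrac12D(\xi\xi^*\|\sigma)+\tfrac12D(\xi^*\xi\|\sigma).\tag{2}$$

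Direct expansion gives
$$\mathcal L^\dagger(X^*X)-(\mathcal L^\dagger X)^*X-X^*\mathcal L^\dagger X=\sum_j[L_j,X]^*[L_j,X].\tag{3}$$
Since $\mathcal L\sigma=0$, the *GNS form* is therefore
$$\mathcal G(X\Omega):=\sum_j\|[L_j,X]\Omega\|^2=-2\operatorname{Re}\operatorname{tr}(\sigma X^*\mathcal L^\dagger X).\tag{4}$$

Put $\varphi(y)=y\coth y$. We use the standard Fourier transforms
$$\frac{y}{\sinh y}=\int_{\mathbb R}e^{iyt}p_1(t)\,dt,\qquad \varphi''(y)=\int_{\mathbb R}e^{iyt}p_2(t)\,dt,\tag{5}$$
where
$$p_1(t)=\frac{\pi}{4\cosh^2(\pi t/2)},\qquad p_2(t)=\frac{\pi t^2}{4\sinh^2(\pi t/2)}.$$
The function $p_1$ is a probability density. The bounds $p_1\le\pi e^{-\pi|t|}$ and $p_2\le\frac4\pi e^{-\pi|t|/2}$ give
$$\int p_1(t)(e^{|t|/2}-1)\,dt\le1,\qquad\int p_2(t)e^{|t|/2}\,dt\le4.\tag{6}$$

**Proposition 3.** If $\mathcal G(\xi)\ge2c\operatorname{Ent}(\xi)$ for all $\xi\in\mathcal H$, then $\mathcal L$ has log-Sobolev rate $c$.

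This reduction is essentially known. See [13] for the formula for $\mathcal Q$, [14, 15] for the passage from LSI to MLSI, and [16, 17] for the resolvent method. We include a short proof.

*Proof.* **LSI.** Let $Q$ be the self-adjoint operator of the form $\mathcal Q$, and let $\Delta\xi=\sigma\xi\sigma^{-1}$. By (4), the operator of $\mathcal G$ is $\Delta^{-1/4}Q\Delta^{1/4}+\Delta^{1/4}Q\Delta^{-1/4}$. Take matrix elements in an eigenbasis of $\Delta$ and use $\int e^{ixt}\operatorname{sech}(2\pi t)\,dt=\frac12\operatorname{sech}(x/4)$. This gives
$$\mathcal Q(\xi)=\int_{\mathbb R}\frac{\mathcal G(U_t\xi)}{\cosh2\pi t}\,dt\ge c\operatorname{Ent}(\xi).$$
Now take $\xi=\rho^{1/2}$.

**MLSI.** By continuity we may assume that $\rho$ is faithful. It then stays faithful under the semigroup. Put $\Delta_\rho\xi=\rho\xi\sigma^{-1}$ and $\zeta_s=\Delta_\rho(\Delta_\rho+s)^{-1}\Omega$. The formula $x\log x=\int_0^\infty\big(\frac{x}{1+s}-\frac{x}{x+s}\big)ds$ gives
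$$D(\rho\|\sigma)=\int_0^\infty\Big(\frac1{1+s}-\Phi_s(\rho)\Big)ds,\qquad\Phi_s(\rho)=\langle\Omega,\zeta_s\rangle.$$
Completing the square shows that
$$\Phi_s(\rho)=\min_{X+Y=1}\big[\operatorname{tr}(\sigma X^*X)+s^{-1}\operatorname{tr}(\rho YY^*)\big],$$
with unique minimizer $X\Omega=\zeta_s$. Along the semigroup, at this minimizer,
$$\dot\Phi_s=\operatorname{tr}\big(\sigma\mathcal L^\dagger(X^*X)\big)+s^{-1}\operatorname{tr}\big(\rho\,\mathcal L^\dagger(YY^*)\big),$$
where the first term is zero by stationarity.

Expand both terms by (3). The terms containing $\mathcal L^\dagger X=-\mathcal L^\dagger Y$ form the derivative of the minimized functional in the direction $\mathcal L^\dagger X$, so they sum to zero. What remains is $\mathcal G(\zeta_s)$ plus a nonnegative term. Thus $\dot\Phi_s\ge\mathcal G(\zeta_s)\ge0$ at all times. Fatou's lemma, applied to difference quotients, gives $-\dot D\ge\int_0^\infty\mathcal G(\zeta_s)\,ds$.

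By (5), for $x,y>0$,
$$\int_0^\infty\frac{x}{x+s}\,\frac{y}{y+s}\,ds=\frac{xy\log(x/y)}{x-y}=\int p_1(t)\,x^{(1-it)/2}y^{(1+it)/2}\,dt .$$
Expanding $\Omega$ in eigenvectors of $\Delta_\rho$ therefore gives
$$\int_0^\infty\mathcal G(\zeta_s)\,ds=\int p_1(t)\,\mathcal G(\xi_t)\,dt,\qquad \xi_t=\Delta_\rho^{(1+it)/2}\Omega=\rho^{(1+it)/2}\sigma^{-it/2}.$$
Since $\xi_t\xi_t^*=\rho$, (2) yields $\mathcal G(\xi_t)\ge cD(\rho\|\sigma)$. Hence $-\dot D\ge cD$. ∎

## 3. A Bakry–Émery criterion

Let $H$ be even. Write $\alpha_z(X)=e^{zH}Xe^{-zH}$ and
$$V_a=\alpha_{-1/4}(\psi_a)=\sigma^{1/4}\psi_a\sigma^{-1/4},\qquad M=\big[\{V_a,V_b^*\}\big]_{a,b=1}^n .$$
Define operators on $\mathcal H$ by
$$d_a(t)\xi=\alpha_{it-1/4}(\psi_a)\,\xi-\xi\,\alpha_{it+1/4}(\psi_a)=\sum_\nu e^{i\nu t}d_a^\nu\xi,$$
$$d_a^\nu\xi=e^{-\nu/4}A_a^\nu\xi-e^{\nu/4}\xi A_a^\nu .$$
Collect them into maps $\nabla(t)=(d_a(t))_a$ and $\nabla^\nu=(d_a^\nu)_a$ from $\mathcal H$ to $\mathcal H^n$. Put
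$$d_a=d_a(0),\qquad\nabla=\nabla(0),\qquad\mathcal N=\nabla^*\nabla,\qquad\mathcal E(\xi)=\|\nabla\xi\|^2.$$
For real $s$ and $t$,
$$d_a(t+s)=U_td_a(s)U_{-t},\qquad d_a(t)(\xi^*)=-(d_a(t)\xi)^*.\tag{7}$$
We also have $d_a(X\Omega)=[V_a,X]\Omega$. The $V_a$ generate the full matrix algebra, so $\ker\nabla=\mathbb C\Omega$.

**Theorem 4.** Suppose that $M\ge\lambda>0$. Suppose also that, for all $\xi\in\mathcal H$ and $t\in\mathbb R$,
$$\|\nabla(t)\xi\|\le e^{|t|}\|\nabla\xi\|,\qquad\|\nabla'(0)\xi\|\le K\|\nabla\xi\|,\qquad\|\nabla''(0)\xi\|\le K\|\nabla\xi\|.\tag{8}$$
Then
$$\operatorname{Ent}(\xi)\le\frac{1+K}{\lambda}\,\mathcal E(\xi)\qquad\text{for all }\xi\in\mathcal H.$$

Let $w=\psi_{\{1,\dots,n\}}$ be the parity operator. It is a Hermitian unitary that commutes with $H$ and anticommutes with each $\psi_a$.

For $H=0$ we have $\lambda=2$ and $K=0$, and $\mathcal N$ is four times the number operator of the generators $iw\psi_a$. Theorem 4 then gives the sharp fermionic LSI of Carlen and Lieb [18].

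The proof uses three lemmas.

**Lemma 5 (Bochner inequality).** If $M\ge\lambda$, then
$$\|\mathcal N\xi\|^2\ge2\lambda\,\mathcal E(\xi)+\sum_a\mathcal E(w\,d_a\xi).$$

*Proof.* For $X$ anticommuting with $w$, put $\ell_X\xi=wX\xi$ and $r_X\xi=w\xi X$. Then $\ell_X^*=-\ell_{X^*}$, $r_X^*=r_{X^*}$, and
$$\{\ell_X,r_Y\}=0,\qquad\{\ell_X,\ell_Y\}\xi=-\{X,Y\}\xi,\qquad\{r_X,r_Y\}\xi=\xi\{X,Y\}.$$
Let $c_a=\ell_{V_a}-r_{V_a^*}$, so that $c_a\xi=w\,d_a\xi$ and $\mathcal N=\sum_ac_a^*c_a$. Since $\{V_a,V_b\}=2\delta_{ab}$,
$$\{c_a,c_b\}=0,\qquad\{c_a,c_b^*\}\xi=M_{ab}\xi+\xi M_{ba}.$$
Consequently
$$\mathcal N^2=\sum_{a,b}c_a^*\{c_a,c_b^*\}c_b+\sum_ac_a^*\mathcal Nc_a .$$
With $\eta_a=c_a\xi$, the first sum contributes
$$\sum_{a,b}\langle\eta_a,M_{ab}\eta_b\rangle+\sum_{a,b}\langle\eta_b^*,M_{ba}\eta_a^*\rangle\ge2\lambda\,\mathcal E(\xi).\qquad∎$$

**Lemma 6 (two-sided Gibbs inequality).** Let $\rho,\rho'$ be faithful states, and put $\Theta\eta=\frac12(\rho\eta+\eta\rho')$. Then for all $\eta\in\mathcal H$,
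$$\langle\eta,(\log\Theta)\eta\rangle\le\operatorname{tr}(\eta^*\eta\log\eta^*\eta)-\|\eta\|^2\log\|\eta\|^2 .$$

*Proof.* Assume $\|\eta\|=1$. Take a singular value decomposition $\eta=\sum_j\mu_j|e_j\rangle\langle f_j|$ with full orthonormal bases. The compression of $\Theta$ to the span of the vectors $|e_j\rangle\langle f_j|$ is diagonal, with entries
$$x_j=\tfrac12\big(\langle e_j,\rho e_j\rangle+\langle f_j,\rho'f_j\rangle\big),\qquad\sum_jx_j=1.$$
The logarithm is operator concave, so the compression of $\log\Theta$ is at most the logarithm of the compression. Hence
$$\langle\eta,(\log\Theta)\eta\rangle\le\sum_j\mu_j^2\log x_j\le\sum_j\mu_j^2\log\mu_j^2.\qquad∎$$

Define the continuous map $G(\xi)=\xi\log(\xi^*\xi)+W\xi$, with the convention $0\log0=0$ on singular values.

**Lemma 7 (chain rule).** Assume (8). Then for $\|\xi\|=1$,
$$\operatorname{Re}\langle\nabla\xi,\nabla G(\xi)\rangle\le\sum_a\operatorname{Ent}(d_a\xi)+2(1+K)\,\mathcal E(\xi).$$

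*Proof.* By continuity we may assume $\xi=\sum_js_j|e_j\rangle\langle f_j|$ with all $s_j>0$. We work with arrays indexed by $(a,j,k)$, multiplied entrywise and measured in the Euclidean norm. Put
$$E^\nu=\langle e_j,A_a^\nu e_k\rangle,\qquad F^\nu=\langle f_j,A_a^\nu f_k\rangle,\qquad u=\log(s_k/s_j),\qquad y=u-\nu/2 .$$

*Step 1: an exact formula.* Define
$$\eta^\nu:=\langle e_j,(d_a^\nu\xi)f_k\rangle=\sqrt{s_js_k}\,\big(e^{y/2}E^\nu-e^{-y/2}F^\nu\big),$$
$$\tilde\eta^\nu:=\langle f_j,d_a^\nu(\xi^*)e_k\rangle=\sqrt{s_js_k}\,\big(e^{y/2}F^\nu-e^{-y/2}E^\nu\big),$$
$$\chi^\nu:=\sqrt{s_js_k}\,\big(e^{y/2}E^\nu+e^{-y/2}F^\nu\big).$$
These satisfy
$$\sinh(y)\,\chi^\nu=\cosh(y)\,\eta^\nu+\tilde\eta^\nu.$$

We have $2\log s_k=\log(s_js_k)+u$ and $2\log s_j=\log(s_js_k)-u$. Hence the $(e_j,f_k)$ entry of $d_a^\nu(\xi\log\xi^*\xi)$ is $\log(s_js_k)\eta^\nu+u\chi^\nu$. Since $[H,A_a^\nu]=\nu A_a^\nu$, the same entry of $d_a^\nu W\xi-Wd_a^\nu\xi$ is $-\frac\nu2\chi^\nu$.

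Add these, sum over $\nu$, and write $\eta=\sum_\nu\eta^\nu$. The array of $d_aG(\xi)-Wd_a\xi$ is
$$\log(s_js_k)\,\eta+\sum_\nu y\chi^\nu=\big(\log(s_js_k)+\varphi(u)\big)\eta+Z_1+Z_2,\tag{9}$$
where
$$Z_1=\sum_\nu\frac{y}{\sinh y}\,\tilde\eta^\nu,\qquad Z_2=\sum_\nu\big(\varphi(u-\nu/2)-\varphi(u)\big)\eta^\nu .$$
This includes the case $y=0$, where $\eta^\nu+\tilde\eta^\nu=0$.

*Step 2: the terms $Z_1$ and $Z_2$.* Put $\eta(t)=\sum_\nu e^{i\nu t}\eta^\nu$, and define $\tilde\eta(t)$ in the same way. Note that $\|\eta\|^2=\mathcal E(\xi)$. By (7) and (8),
$$\|\eta'(t)\|,\ \|\eta''(t)\|\le K\|\nabla U_{-t}\xi\|=K\|\nabla(t)\xi\|\le Ke^{|t|}\|\eta\|.$$
Using (7) again and integrating the bound on $\eta'$,
$$\|\tilde\eta(t)\|=\|\eta(t)\|\le\big(1+K(e^{|t|}-1)\big)\|\eta\|.$$
By (5) and Taylor's formula,
$$Z_1=\int p_1(t)\,e^{iut}\,\tilde\eta(-t/2)\,dt,$$
$$Z_2=\frac i2\varphi'(u)\,\eta'(0)-\frac14\int_0^1(1-\theta)\int p_2(t)\,e^{iut}\,\eta''(-\theta t/2)\,dt\,d\theta .$$
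Multiplication by $e^{iut}$ preserves the norm. The function $\varphi$ is convex with asymptotic slopes $\pm1$, so $|\varphi'|\le1$. Now (6) gives
$$\|Z_1\|\le(1+K)\|\eta\|,\qquad\|Z_2\|\le K\|\eta\|.\tag{10}$$

*Step 3: the main term.* The even function $\varphi(u)-\log\cosh u$ equals $1$ at $0$. For $u>0$ its derivative is $(\tanh u-u)/\sinh^2u\le0$. Therefore
$$\log(s_js_k)+\varphi(u)\le1+\log\frac{s_j^2+s_k^2}{2}.$$
Apply Lemma 6 to each $d_a\xi$, with $\rho=\xi\xi^*$ and $\rho'=\xi^*\xi$. This gives
$$\sum_{a,j,k}\big(\log(s_js_k)+\varphi(u)\big)|\eta_{a,j,k}|^2+\sum_a\langle d_a\xi,Wd_a\xi\rangle\le\mathcal E(\xi)+\sum_a\operatorname{Ent}(d_a\xi).$$
Pair (9) with $\eta$ and use (10) to conclude. ∎

*Proof of Theorem 4.* Fix $\varepsilon>0$ and let
$$C=\max_{\|\xi\|=1}\frac{\operatorname{Ent}(\xi)}{\mathcal E(\xi)+\varepsilon}>0 .$$
Let $\xi$ be a maximizer. Since $\operatorname{Ent}(\xi)>0$, we have $\xi\notin\mathbb C\Omega$, and so $\mathcal E(\xi)>0$. By homogeneity,
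$$\operatorname{Ent}(\eta)\le C\big(\mathcal E(\eta)+\varepsilon\|\eta\|^2\big)\quad\text{for all }\eta\in\mathcal H,\tag{11}$$
with equality at $\xi$.

The functional $\operatorname{Ent}$ is $C^1$ even at singular matrices. Indeed, $\operatorname{tr}(\eta^*\eta\log\eta^*\eta)$ is half the trace of the $C^1$ function $x^2\log x^2$ applied to $\left(\begin{smallmatrix}0&\eta\\\eta^*&0\end{smallmatrix}\right)$. The differential of $\operatorname{Ent}$ at the unit vector $\xi$ is $2\operatorname{Re}\langle G(\xi),\cdot\,\rangle$. Hence (11) implies
$$G(\xi)=C(\mathcal N+\varepsilon)\xi .$$

Pair this equation with $\mathcal N\xi$ and use Lemma 7. Then apply (11) to each $w\,d_a\xi$, noting that $\operatorname{Ent}(w\eta)=\operatorname{Ent}(\eta)$. We obtain
$$\begin{aligned}C\|\mathcal N\xi\|^2+C\varepsilon\,\mathcal E(\xi)&\le\sum_a\operatorname{Ent}(w\,d_a\xi)+2(1+K)\mathcal E(\xi)\\&\le C\sum_a\mathcal E(w\,d_a\xi)+C\varepsilon\,\mathcal E(\xi)+2(1+K)\mathcal E(\xi).\end{aligned}$$
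By Lemma 5, $2\lambda C\,\mathcal E(\xi)\le2(1+K)\mathcal E(\xi)$. Thus $C\le(1+K)/\lambda$. Let $\varepsilon\to0$ in (11). ∎

## 4. Approximate modular closure

**Definition.** An even Hamiltonian is *$(R,\kappa)$-closed* if there are a Hermitian scalar $n\times n$ matrix $\mathsf h$ with $\|\mathsf h\|\le R$, and an entire family $T(t)$ of operators on $\mathcal H^n$, such that
$$\nabla'(t)=iT(t)\nabla(t),\qquad\sup_{t\in\mathbb C,\ |t|\le1}\|T(t)-\mathsf h\|\le\kappa,\qquad\|M-2e^{-\mathsf h/2}\|\le\kappa .$$

Quadratic Hamiltonians have $\kappa=0$. This is the exact closure used in [1].

**Proposition 8.** Let $\kappa_R=\frac14e^{-(R+1)^2/4}$. There is $c(R)>0$ such that, if $H$ is $(R,\kappa_R)$-closed, then every standard sampler satisfies $\mathcal G\ge2c(R)\operatorname{Ent}$.

*Proof.* Write $\kappa=\kappa_R$. The bound
$$\|(\nabla'(t)-i\mathsf h\nabla(t))\xi\|\le\kappa\|\nabla(t)\xi\|$$
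holds at $t=0$, and hence for all real $t$ by (7). Grönwall's inequality, applied to $e^{-it\mathsf h}\nabla(t)\xi$, gives
$$\|\nabla(t)\xi-e^{it\mathsf h}\nabla\xi\|\le(e^{\kappa|t|}-1)\|\nabla\xi\|.\tag{12}$$
We have $\nabla''(0)=(iT'(0)-T(0)^2)\nabla$, and $\|T'(0)\|\le\kappa$ by Cauchy's estimate. So (8) holds with $K=(R+1)^2+1$. Also $M\ge2e^{-R/2}-\kappa\ge e^{-R/2}$. Theorem 4 now gives $\operatorname{Ent}\le C_R\,\mathcal E$, with $C_R$ depending only on $R$.

Next define the filtered gradients
$$\nabla_\mu=\sum_\nu e^{-(\nu-\mu)^2/4}\nabla^\nu=\pi^{-1/2}\int e^{-t^2-i\mu t}\,\nabla(t)\,dt .$$
By (12) and the bound $e^{\kappa|t|}-1\le\kappa(e^{|t|}-1)$,
$$\|\nabla_\mu\xi-e^{-(\mathsf h-\mu)^2/4}\nabla\xi\|\le\kappa(2e^{1/4}-1)\|\nabla\xi\|\le2\kappa\|\nabla\xi\|.$$
For $|\mu|\le1$ we have $e^{-(\mathsf h-\mu)^2/4}\ge4\kappa$, so $\|\nabla_\mu\xi\|\ge2\kappa\|\nabla\xi\|$. Therefore
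$$\operatorname{Ent}(\xi)\le C_R'\|\nabla_\mu\xi\|^2\qquad(|\mu|\le1).\tag{13}$$

For a jump $L=\sum_\nu l(\nu)A_a^\nu$ and $\xi=X\Omega$, we have $[L,X]\Omega=\sum_\nu l(\nu)e^{\nu/4}d_a^\nu\xi$. For the CKG samplers, completing the square gives
$$\mathcal G(\xi)=(2\pi)^{-1/2}\int\gamma(\omega)\,e^{\omega/2+1/8}\,\|\nabla_{\omega+1/2}\,\xi\|^2\,d\omega .$$
Restrict the integral to $|\omega+\frac12|\le1$ and use (13).

For the Davies sampler, $\mathcal G(\xi)=\sum_\nu e^{-|\nu|/2}\|\nabla^\nu\xi\|^2$. Apply (13) with $\mu=0$ to $U_{-t}\xi$:
$$\operatorname{Ent}(\xi)\le C_R'\Big\|\sum_\nu e^{i\nu t}e^{-\nu^2/4}\nabla^\nu\xi\Big\|^2 .$$
The long-time average in $t$ removes the cross terms. Since $e^{-\nu^2/2}\le e^{1/8}e^{-|\nu|/2}$, we get $\operatorname{Ent}\le e^{1/8}C_R'\,\mathcal G$. ∎

## 5. Verifying closure

### 5.1 Series for $T$ and $M$

If $a\notin I$, then $[\psi_I,\psi_a]=0$. If $a\in I$, then
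$$[\psi_I,\psi_a]=2\epsilon_{I,a}\,\psi_{b_1}\cdots\psi_{b_r},\qquad|\epsilon_{I,a}|=1,\tag{14}$$
where $b_1<\dots<b_r$ are the elements of $I\setminus\{a\}$. The Leibniz rule gives
$$[[H,\psi_a],X]=\sum_b\mathsf T_{ab}\big([\psi_b,X]\big).$$
Here $\mathsf T_{aa}=0$. For $b\ne a$, the map $\mathsf T_{ab}$ is the sum, over all $I\ni a,b$, of
$$Y\mapsto2\epsilon_{I,a}h_I\,(\psi_{b_1}\cdots\psi_{b_{l-1}})\,Y\,(\psi_{b_{l+1}}\cdots\psi_{b_r}),\qquad b_l=b.\tag{15}$$

Put $z=it-\frac14$, $z'=it+\frac14$ and $S_tX=e^{zH}Xe^{-z'H}$. Conjugation by $S_t$ turns the map $Y\mapsto X_1YX_2$ into $Y\mapsto\alpha_z(X_1)Y\alpha_{z'}(X_2)$. Hence
$$d_a(t)=S_t[\psi_a,\cdot\,]S_t^{-1},\qquad d_a'(t)=iS_t[[H,\psi_a],\cdot\,]S_t^{-1}.$$
So $\nabla'(t)=iT(t)\nabla(t)$ holds with $T(t)_{ab}=S_t\mathsf T_{ab}S_t^{-1}$. Also $M_{ab}=\alpha_{-1/4}(\{\psi_a,\alpha_{1/2}(\psi_b)\})$.

Write $\operatorname{ad}=[H,\cdot\,]$. Expanding the exponentials gives
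$$T(t)=\sum_{k,m\ge0}z^kz'^m\,T^{k,m},\qquad M=\sum_{k,m\ge0}(-\tfrac14)^k(\tfrac12)^m\,M^{k,m}.\tag{16}$$
Here $T^{k,m}_{ab}$ is obtained by applying $\operatorname{ad}^k/k!$ to the left words and $\operatorname{ad}^m/m!$ to the right words in (15), and
$$M^{k,m}_{ab}=\frac{\operatorname{ad}^k\{\psi_a,\operatorname{ad}^m\psi_b\}}{k!\,m!}.$$
As functions of the couplings $h=(h_I)$, the matrices $T^{k,m}$ and $M^{k,m}$ are homogeneous polynomials of degrees $k+m+1$ and $k+m$. We have $M^{0,0}=2$. For $|t|\le1$ we have $|z|,|z'|\le\frac54$.

### 5.2 A commutative majorant

For $x\in\mathbb C^n$, let $P(x)=\sum_Ih_I\prod_{a\in I}x_a$. Define the vector field $v$ with components $v_b=2\partial_bP$, and the derivation $\mathcal D=\sum_bv_b\partial_b$. With $\mathbf 1=(1,\dots,1)$, put
$$f^{k,m}_{ab}(h)=\frac{(\mathcal D^k\partial_a\mathcal D^mx_b)(\mathbf 1)}{k!\,m!}.$$
This is a polynomial in $h$ with nonnegative coefficients.

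For a block matrix $X(h)$ with polynomial entries, write $X\prec f$ if every coefficient of $X_{ab}$ has norm at most the corresponding coefficient of $f_{ab}$.

**Lemma 9.**

(i) $M^{k,m}\prec2f^{k,m}$ and $T^{k,m}\prec f^{k+m,1}$.

(ii) Fix numerical couplings $h$. Suppose that the solution of $\dot x=v(x)$, $x(0)=\mathbf 1$, is holomorphic for $|s|<2\tau$, and that the Jacobian satisfies $\|v'(x(s))\|\le\Lambda$ there. Then $\|f^{k,m}(h)\|\le e^{\Lambda\tau}\tau^{-k-m}$.

*Proof.* (i) Consider formal sums of terms of the form (scalar) × (monomial in $h$) × (word in the $\psi_b$), without simplifying words. The *shadow* of such a sum is the polynomial obtained by replacing each scalar by its modulus and each $\psi_b$ by $x_b$.

By (14), $\operatorname{ad}\psi_b$ has shadow $v_b$. By the Leibniz rule, $\operatorname{ad}$ acts on shadows as $\mathcal D$. All words in $\operatorname{ad}^m\psi_b$ have odd length. On a word of odd length, $\{\psi_a,\cdot\,\}$ deletes one occurrence of $\psi_a$ in all possible ways, with coefficients $\pm2$. It therefore acts on shadows as $2\partial_a$. Words are unitary, so setting $x=\mathbf 1$ proves the first claim.

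In (15), let $X_1,X_2$ be the shadows of the left and right words. The sum of $2h_IX_1X_2$ over $I$ is $2\partial_a\partial_bP=\partial_a\mathcal Dx_b$. Coefficientwise,
$$\frac{\mathcal D^kX_1}{k!}\,\frac{\mathcal D^mX_2}{m!}\le\frac{\mathcal D^{k+m}(X_1X_2)}{(k+m)!}.$$
Two-sided multiplication by words is unitary on $\mathcal H$, which proves the second claim.

(ii) Let $\phi_t$ be the local flow of $v$, and let $Z(s,t)$ be the Jacobian of $\phi_t$ at $x(s)$. The Taylor series of $Z(s,t)_{ba}$ is $\sum_{k,m} s^kt^mf^{k,m}_{ab}$. The matrix $Z$ solves the linear equation
$$\partial_tZ=v'(x(s+t))\,Z,\qquad Z(s,0)=1 .$$
So it is holomorphic and bounded by $e^{\Lambda\tau}$ for $|s|,|t|<\tau$. Apply Cauchy's estimates. ∎

### 5.3 Proof of Theorem 1

In this subsection $C$ denotes constants that depend only on $q$. We first take $h=J$ and write $H_J=\sum_IJ_I\psi_I$.

*Step 1: the classical flow.* Let $\mathsf J$ be the symmetric $q$-linear form with $\mathsf J(x,\dots,x)=P(x)$. Let $\|\mathsf J\|$ be its supremum over $q$-tuples of real unit vectors.

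For each such tuple, $\mathsf J(u_1,\dots,u_q)=\sum_Ia_IJ_I$ with $\sum_Ia_I^2\le1$. This variable is subgaussian with variance proxy $n^{1-q}$, so its $L^{4n}$ norm is at most $Cn^{1-q/2}$. The unit sphere has a $\frac1{2q}$-net of size at most $(1+4q)^n$, and $\|\mathsf J\|$ is at most twice the maximum of $|\mathsf J|$ over tuples from the net. Hence
$$(\mathbb E\|\mathsf J\|^{4n})^{1/4n}\le Cn^{1-q/2}.$$

Put $\Lambda=1+\sup\{\|v'(x)\|:x\in\mathbb C^n,\ |x|_2\le2\sqrt n\}$. Since $v'(x)=2q(q-1)\mathsf J(\cdot,\cdot,x,\dots,x)$, we have $\Lambda\le1+Cn^{q/2-1}\|\mathsf J\|$. Therefore
$$(\mathbb E\Lambda^{4n})^{1/4n}\le C.\tag{17}$$
On the ball $|x|_2\le2\sqrt n$ we have $|v(x)|_2\le\Lambda|x|_2$. By Grönwall's inequality along rays, the solution starting at $\mathbf 1$ exists and stays in this ball for complex $|s|<1/(2\Lambda)$. Lemma 9(ii), with $\tau=1/(4\Lambda)$, gives
$$\|f^{k,m}(J)\|\le2(4\Lambda)^{k+m}.\tag{18}$$

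*Step 2: degrees at most $n$.* Let $X$ be one of the matrices $M^{k,m}$ or $T^{k,m}$, of degree $\ell$ with $1\le\ell\le n$. Let $f$ be its majorant from Lemma 9(i). By (18), $\|f(J)\|\le(16\Lambda)^\ell$.

The entries of $X$ act on a space of dimension at most $2^n$. Every monomial in the $J_I$ has nonnegative expectation, by independence and symmetry. Expanding the trace term by term, as in [19], we get for every integer $r\ge1$
$$\mathbb E\|X\|^{2r}\le\mathbb E\operatorname{tr}(X^*X)^r\le2^n\,\mathbb E\operatorname{tr}(f^{\mathsf T}f)^r\le n2^n\,\mathbb E(16\Lambda)^{2r\ell}.$$
Choose $r=\lceil n/\ell\rceil$, so that $2n\le2r\ell\le4n$. By (17), the right side is at most $C^{2r\ell}$. Markov's inequality gives
$$\mathbb P\big(\|X\|>(e^3C)^\ell\big)\le e^{-6n}.$$

The same expansion gives $\mathbb E\|H_J\|^{2n}\le2^n\,\mathbb E(\sum_IJ_I)^{2n}\le(Cn)^{2n}$, because $\sum_IJ_I$ has variance proxy at most $n$. So $\|H_J\|\le e^3Cn$ except with probability $e^{-6n}$.

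We have listed at most $2(n+1)^2+1$ bad events. With probability at least $1-e^{-n}$, none of them occurs. Assume this from now on.

*Step 3: degrees above $n$.* If $\ell>n$, then $k+m\ge n$. Use $\|\operatorname{ad}\|\le2\|H_J\|$, $|J_I|\le\|H_J\|$ and $k!\,m!\ge((k+m)/2e)^{k+m}$. These give
$$\|X\|\le2n^{q+1}(1+\|H_J\|)\Big(\frac{4e\|H_J\|}{k+m}\Big)^{k+m}\le C^\ell .$$

*Step 4: conclusion.* Every coefficient of degree $\ell\ge1$ in (16) now has norm at most $C^\ell$. For $H=\beta H_J$ and $|t|\le1$, homogeneity gives
$$\|T(t)\|+\|M-2\|\le\sum_{\ell\ge1}2(\ell+1)\big(\tfrac54C\beta\big)^\ell .$$
Choose $\beta_q$ so small that this sum is at most $\kappa_0$ and $\|H\|\le n$ for all $\beta\le\beta_q$. Then $H$ is $(0,\kappa_0)$-closed. Propositions 8 and 3 give (1) with the universal constant $c=c(0)$.

Finally, $D(\rho\|\sigma)\le2\|H\|+\frac n2\log2\le3n$. Pinsker's inequality gives $\|e^{t\mathcal L}\rho-\sigma\|_1^2\le6ne^{-ct}$. ∎

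### 5.4 Proof of Theorem 2

**(a)** Write $[H_0,\psi_a]=\sum_b\mathsf h_{ab}\psi_b$. The matrix $\mathsf h$ is Hermitian with absolute row sums at most $R$, so $\|\mathsf h\|\le R$. For the Hamiltonian $H_0$ we have $\alpha_z(\psi_a)=\sum_b(e^{z\mathsf h})_{ab}\psi_b$. Hence $T(t)=\mathsf h$ and $M=2e^{-\mathsf h/2}$ in that case.

Put
$$\Lambda=R+1,\qquad b_*=e^{4\Lambda},\qquad g_1=\frac1{2q(2b_*)^q},$$
and suppose $|H_1|_{\rm loc}\le g$ with $0<g<g_1$. Consider the nonnegative couplings $\bar h_I=|h_{0,I}|+(g_1/g)|h_{1,I}|$ and their vector field $v$.

On the polydisc $|x|_\infty\le2b_*$, the symmetric matrix $v'(x)$ has absolute row sums at most $R+2g_1q(2b_*)^q=\Lambda$. Thus $\|v'(x)\|\le\Lambda$ and $|v(x)|_\infty\le\Lambda|x|_\infty$ there. The solution starting at $\mathbf 1$ therefore exists and satisfies $|x(s)|_\infty\le b_*$ for $|s|<4$. Lemma 9(ii) gives
$$\|f^{k,m}(\bar h)\|\le e^{2\Lambda}2^{-k-m}.$$

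If $X\prec f$ and $|h_I|\le\bar h_I$ for all $I$, then $\|X(h)\|\le\|f(\bar h)\|$. Evaluate the series (16) at the couplings of $H_0+\zeta H_1$. By Lemma 9(i), for $|t|\le1$ both series are holomorphic in $|\zeta|<g_1/g$ and bounded there by $4e^{2\Lambda}$.

By the Schwarz lemma, their values at $\zeta=1$ and $\zeta=0$ differ by at most $8e^{2\Lambda}g/g_1$. So $H$ is $(R,\kappa_R)$-closed if we take
$$g=g(q,R):=\tfrac18\,g_1\kappa_Re^{-2\Lambda}.$$
Apply Propositions 8 and 3.

**(b)** Suppose first that the number $N$ of qubits is even. Let $\theta_1,\dots,\theta_N$ be Majorana matrices on an auxiliary space of dimension $2^{N/2}$. The $3N$ matrices
$$X_i\otimes\theta_i,\qquad Y_i\otimes\theta_i,\qquad Z_i\otimes\theta_i$$
are Majorana matrices of size $2^{3N/2}$. Each single-site Pauli matrix is, up to a phase, a product of two of them at that site. So $H\otimes1$ is an even Hamiltonian of degree at most $2k$ and local strength at most $g(2k,0)$. By the proof of (a), its samplers satisfy $\mathcal G\ge2c(0)\operatorname{Ent}$.

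The jumps of these samplers are $L\otimes\theta_i$, where $L$ is a jump of the qubit sampler at site $i$. Let $\iota$ be the identity on the auxiliary space, normalized in Hilbert–Schmidt norm. On vectors $\xi\otimes\iota$, both $\mathcal G$ and $\operatorname{Ent}$ equal their qubit counterparts at $\xi$. So $\mathcal G\ge2c(0)\operatorname{Ent}$ holds for the qubit sampler.

If $N$ is odd, first add an idle qubit and tensor $\xi$ with its normalized identity. The additional jumps contribute zero. In both cases Proposition 3 completes the proof. ∎
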